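\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=red]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}[defn]{Example}
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gr}{gr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathcal E}

\title{A Tits alternative for null and tame flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a tame $G$-flow is zero-dimensional or expansive, then it has an invariant probability measure or $G$ contains a nonabelian free subgroup. For arbitrary tame flows we show that an invariant measure exists whenever $G$ satisfies a nontrivial law, but that the absence of free subgroups is not enough, even for null flows. In particular von Neumann's problem has a positive answer for groups definable in NIP theories, and a topological group satisfying a law has a fixed point on every tame flow if and only if it is minimally almost periodic.
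\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a topological group. By a \emph{$G$-flow} we mean a nonempty compact Hausdorff space on which $G$ acts continuously. A flow is \emph{tame} if no pair of disjoint closed sets has infinitely many independent translates, and \emph{null} if every such pair has only boundedly many (see Definition \ref{defn: tame}). Tameness goes back to K\"ohler \cite{Kohler}, and these combinatorial descriptions are due to Kerr and Li \cite{KerrLi}. The metrizable tame flows are those that can be represented on Banach spaces not containing $\ell^1$ \cite{GM12}. In model theory, null flows arise as type spaces of NIP theories.

It is natural to ask which groups have a fixed point on every tame flow, that is, for which $G$ the universal minimal tame flow $M_t(G)$ is a point. Glasner and Megrelishvili \cite{GM18} proved that $S_\infty$ is such a group. Codenotti \cite{Cod} extended this to automorphism groups of Fra\"iss\'e structures with free amalgamation, and obtained a similar result for null flows. For a general group the difficulty lies in finding an invariant measure. Once there is one, only compact quotients of $G$ can prevent a fixed point, and a detailed structure theory is available: Glasner \cite{Gla18} showed that a minimal metrizable tame flow with an invariant measure is a uniquely ergodic, almost one-to-one extension of an equicontinuous flow, and Hoffmann and Krupi\'nski \cite{HK1,HK2} have recently extended parts of this theory to nonmetrizable flows.

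The basic tame flow with no invariant measure is the boundary of the free group $F_2$. Von Neumann's problem asks whether every discrete group that has a flow with no invariant measure contains $F_2$. The answer is negative \cite{Ols}, and there are even nonamenable groups satisfying a law \cite{Adian}. We solve the same problem for tame flows. Below, \emph{invariant measure} always means invariant Radon probability measure.

\begin{thm}\label{thm: main1}
Let $G\curvearrowright X$ be a tame flow which is zero-dimensional or expansive. Then $X$ has an invariant measure or $G$ contains $F_2$.
\end{thm}

Recall that $G$ \emph{satisfies a law} if some nontrivial reduced word evaluates to $1$ on all tuples from $G$. Under this hypothesis no restriction on the flow is needed.

\begin{thm}\label{thm: main2}
If $G$ satisfies a law, then every tame $G$-flow has an invariant measure.
\end{thm}

The common generalization of these two statements is false.

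\begin{thm}\label{thm: main3}
There is a two-generated discrete group which does not contain $F_2$ and has a metrizable null flow with no invariant measure.
\end{thm}

We state two consequences here; others are in Section \ref{section: applications}. The first settles the fixed point question for groups satisfying a law. It yields finitely generated nonamenable groups with $M_t(G)$ trivial (Example \ref{ex: Burnside}).

\begin{cor}\label{cor: fixed points}
For a topological group $G$ satisfying a law the following are equivalent.
\begin{enumerate}
\item Every tame $G$-flow has a fixed point.
\item Every null $G$-flow has a fixed point.
\item $G$ is minimally almost periodic, that is, every continuous homomorphism from $G$ to a compact group is trivial.
\end{enumerate}
\end{cor}

A group definable in a first-order structure is \emph{definably amenable} if its definable subsets carry a left-invariant finitely additive probability measure \cite{HPP}. This is the standing hypothesis of much of the theory of NIP groups \cite{CS}. Stonestrom \cite{Sto} characterized it, for NIP groups, by the existence of an f-generic type. We obtain a purely algebraic sufficient condition.

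\begin{cor}\label{cor: NIP}
Let $G$ be a group definable in an NIP structure $\mathcal M$. If $G(\mathcal M)$ does not contain $F_2$, then $G$ is definably amenable.
\end{cor}

Alternatives between an invariant measure and a free subgroup, in the spirit of Tits' theorem \cite{Tits}, were known for particular spaces. Margulis \cite{Mar} proved one for the circle, confirming a conjecture of Ghys. Duchesne and Monod \cite{DM} treated dendrites, and Shi, Wang and Yu \cite[Theorem 7.6]{SWY} recently treated all regular curves. For these spaces the alternative follows from Theorem \ref{thm: main1} (see Example \ref{ex: curves}). There are also alternatives for certain groups of homeomorphisms of Cantor sets \cite{MM,Gil}; those actions need not be tame and are not covered here. We know of no earlier alternative derived from tameness, nullness or NIP.

In Section \ref{section: proximal} we show, by a Baire category argument on limits of graphs, that a group with a nontrivial minimal proximal tame flow satisfies no law. The group contains $F_2$ if, in addition, some open set can be contracted to a point. Using contractible neighbourhoods to play ping-pong is an idea from \cite{Tits,Mar}. The main step is in Section \ref{section: expansive}, where we obtain a contractible open set from tameness and expansiveness. Theorem \ref{thm: main3} is proved in Section \ref{section: counterexample}. We do not know whether Theorem \ref{thm: main1} holds for all finite-dimensional tame flows.

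\section{Definitions and background}\label{section: background}

\subsection{Null and tame flows}

\begin{defn}\label{defn: tame}
Let $X$ be a $G$-flow and $A_0,A_1\subseteq X$. A set $I\subseteq G$ is an \emph{independence set} for $(A_0,A_1)$ if $\bigcap_{g\in J}g^{-1}A_{\sigma(g)}\neq\varnothing$ for every finite $J\subseteq I$ and every $\sigma\colon J\to\{0,1\}$. The flow is \emph{tame} if no pair of disjoint closed sets has an infinite independence set. It is \emph{null} if no such pair has arbitrarily large finite independence sets.
\end{defn}

By \cite[Proposition 5.4]{KerrLi}, a flow is null as soon as any two distinct points have neighbourhoods whose independence sets are of bounded size. For tameness we use the following form of Rosenthal's dichotomy.

\begin{prop}[\cite{Ros}; see also \cite{KerrLi,GM18}]\label{prop: Rosenthal}
For a $G$-flow $X$ and a real function $f\in C(X)$ the following are equivalent.
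\begin{enumerate}
\item There are no $r<s$ such that $(\{f\leq r\},\{f\geq s\})$ has an infinite independence set.
\item Every sequence in $\{f\circ g\mid g\in G\}$ has a pointwise convergent subsequence.
\end{enumerate}
\end{prop}

Call such a function \emph{tame}. By Urysohn's lemma, $X$ is tame if and only if all $f\in C(X)$ are tame. By (2) the tame functions form a closed unital subalgebra, so it is enough that they separate points. Tameness passes to subflows, to factors and to the actions of subgroups. A metrizable flow $X$ is tame if and only if every sequence in $G$ has a subsequence converging pointwise on $X$. In that case the flow $P(X)$ of probability measures on $X$ is also tame, by dominated convergence.

\begin{remark}\label{rem: splitting}
Let $A_0,A_1\subseteq X$ be disjoint, and let $\mathcal S$ be a nonempty family of nonempty subsets of $X$. Suppose that for all $S_1,\dots,S_N\in\mathcal S$ there is $g\in G$ with $S_j\cap g^{-1}A_i\in\mathcal S$ for all $j\leq N$ and $i\in\{0,1\}$. Then $(A_0,A_1)$ has an infinite independence set: start with one member of $\mathcal S$, and at step $n$ apply the hypothesis to the $2^n$ sets obtained so far.
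\end{remark}

A flow on a compact metric space $(X,d)$ is \emph{expansive} if there is $c>0$ such that for all $x\neq x'$ some $g\in G$ satisfies $d(gx,gx')>c$. Subshifts over countable groups, with finite alphabet, are expansive.

\begin{lemma}\label{lem: reduction}
Let $X$ be a tame $G$-flow with no invariant measure. There are a countable subgroup $H\leq G$ and a metrizable tame $H$-flow $X'$ with no invariant measure. If $X$ is zero-dimensional or expansive, then $X'$ can be chosen expansive.
\end{lemma}

\begin{proof}
By compactness of $P(X)$ there are $f_1,\dots,f_n\in C(X)$ and $g_1,\dots,g_n\in G$ such that no $\mu\in P(X)$ satisfies $\mu(f_i\circ g_i)=\mu(f_i)$ for all $i$. If $X$ is zero-dimensional, the $f_i$ can be taken to be indicator functions of clopen sets. Let $H=\langle g_1,\dots,g_n\rangle$, and let $X'$ be the image of $X$ under $x\mapsto(f_i(hx))_{i\leq n,\,h\in H}$. This is a metrizable factor of $H\curvearrowright X$, and a subshift in the zero-dimensional case. Every probability measure on $X'$ lifts to $X$, so none is invariant.

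If $X$ is expansive, take instead $X'=X$. Countably many of the open sets $\{(x,x')\mid d(gx,gx')>c\}$ cover the complement of the diagonal, and we add the corresponding elements $g$ to the generators of $H$.
\end{proof}

\emph{From now until Section \ref{section: applications}, groups are countable and discrete and flows are metrizable}, except when we deduce the main theorems through Lemma \ref{lem: reduction}.

\subsection{Ultrafilters and proximality}

We recall some standard facts, for which see \cite{Aus,Gla76}. The compact space $\beta G$ of ultrafilters on $G$ is a semigroup acting on every $G$-flow by $pz=\lim_{g\to p}gz$. The maps $p\mapsto pz$ are continuous, and continuous equivariant maps commute with the action of $\beta G$. Every left ideal of $\beta G$ contains a minimal left ideal $M$, which is closed and has the following properties.
\begin{itemize}
\item If $v\in M$ is idempotent, then $pv=p$ for all $p\in M$, and $vM$ is a group with identity $v$.
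\item If $Z$ is a minimal flow and $z\in Z$, then $Mz=Z$ and some idempotent of $M$ fixes $z$.
\end{itemize}

A finite tuple in a flow is \emph{proximal} if some $p\in\beta G$ sends all its entries to the same point. Translating all entries by one element of $G$ preserves this property. A flow $Y$ is \emph{proximal} if all pairs, equivalently all finite tuples, are proximal. In that case the set of $p\in\beta G$ that are constant on $Y$ is nonempty by compactness. It is a two-sided ideal, so it contains every minimal left ideal. The next result is due to Furstenberg and Glasner.

\begin{prop}[{\cite[Chapter III]{Gla76}}]\label{prop: boundary}
For every flow $X$, the flow $P(X)$ has a minimal proximal subflow.
\end{prop}

Finally, a factor map between minimal flows is \emph{semi-open}: the image of a nonempty open set has nonempty interior. Consequently preimages of comeagre sets are comeagre.

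\subsection{The circle operation}

The nonempty closed subsets of a flow $Z$ form a flow $2^Z$ under the Hausdorff metric. For $p\in\beta G$ and nonempty $W\subseteq Z$, write $p\circ W$ for the limit of $g\overline W$ along $p$ in $2^Z$. Thus $z\in p\circ W$ if and only if
\[
\{g\in G\mid gW\cap U\neq\varnothing\}\in p\quad\text{for every neighbourhood $U$ of $z$.}
\]
This operation is monotone in $W$ and continuous in $p$. It satisfies $pW\subseteq p\circ W$ and $p\circ(q\circ W)=(pq)\circ W$, and it commutes with continuous equivariant maps.

\begin{defn}
A nonempty open set $W\subseteq Z$ is \emph{contractible} if $p\circ W$ is a singleton for some $p\in\beta G$. For $p\in\beta G$, let $Z_p$ be the set of $z\in Z$ which have, for every $\eps>0$, an open neighbourhood $W$ with $\diam(p\circ W)<\eps$.
\end{defn}

The following is a variant of the fact that elements of the enveloping semigroup of a tame flow are fragmented maps \cite{GM12}.

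\begin{lemma}\label{lem: generic}
If $Z$ is tame, then $Z_p$ is a dense $G_\delta$ for every $p\in\beta G$.
\end{lemma}

\begin{proof}
It suffices to show that, for each $\eps>0$, the union of the open sets $W$ with $\diam(p\circ W)<\eps$ is dense. Suppose that it misses a nonempty open set $W_0$. Cover the set of pairs at distance at least $\eps$ by finitely many products $A_{l,0}\times A_{l,1}$ of open sets with disjoint closures. For each nonempty open $W\subseteq W_0$, the set of indices $l$ such that $p\circ W$ meets both $A_{l,0}$ and $A_{l,1}$ is nonempty, and it decreases with $W$. After shrinking $W_0$ we may therefore assume that one index $l$ works for all $W$.

Given finitely many nonempty open subsets of $W_0$, there is then a single $g\in G$ taking each of them to a set which meets both $A_{l,0}$ and $A_{l,1}$. By Remark \ref{rem: splitting} this contradicts tameness.
\end{proof}

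\section{Proximal flows, laws and free subgroups}\label{section: proximal}

Throughout this section $Y$ is a minimal proximal tame $G$-flow with more than one point. It has no isolated points, since otherwise it would be finite by minimality, and hence not proximal.

\subsection{Limits of graphs}

For $R\subseteq Y\times Y$ and $U\subseteq Y$, put $R(U)=\{y'\mid (y,y')\in R\text{ for some }y\in U\}$. Write $R^{1}=R$, and $R^{-1}$ for the inverse relation. Let $\E\subseteq 2^{Y\times Y}$ be the closure of the set of graphs $\gr(g)=\{(y,gy)\mid y\in Y\}$, $g\in G$. The coordinatewise action of $G\times G$ on $Y\times Y$ makes $\E$ a $(G\times G)$-flow, since $(h_1,h_2)\gr(g)=\gr(h_2gh_1^{-1})$. The homeomorphism $R\mapsto R^{-1}$ of $\E$ takes minimal subflows to minimal subflows.

\begin{lemma}\label{lem: relations}
Let $\R$ be a minimal $(G\times G)$-subflow of $\E$.
\begin{enumerate}
\item For each $R\in\R$ there is a unique $\alpha(R)\in Y$ with $Y\times\{\alpha(R)\}\subseteq R$, and the set
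\[
D(R)=\{y\in Y\mid R(y)=\{\alpha(R)\}\}
\]
is comeagre.
\item The map $\alpha\colon\R\to Y$ is continuous, and preimages of comeagre sets under $\alpha$ are comeagre. The set $\{(R,y)\mid y\in D(R)\}$ is $G_\delta$ in $\R\times Y$.
\item If $Y$ has a contractible open set, then $D(R)$ is open for every $R\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any $R\in\E$ is the limit of $\gr(g)$ along some $p\in\beta G$. Then $R(y)$ is the intersection of the sets $p\circ W$ over all neighbourhoods $W$ of $y$. So $R(y)$ is nonempty for every $y$, and it is a singleton for comeagre many $y$ by Lemma \ref{lem: generic}.

Choose $q\in\beta G$ constant on $Y$, with value $y_0$. For any $R\in\R$, the limit of $(1,g)R$ along $q$ belongs to $\R$ and contains $Y\times\{y_0\}$. The members of $\R$ containing some set $Y\times\{y\}$ thus form a nonempty, closed, invariant set, which must be all of $\R$. Together with the previous paragraph this proves (1).

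(2) The graph of $\alpha$ is closed, so $\alpha$ is continuous. We have $\alpha((h_1,h_2)R)=h_2\alpha(R)$. Hence $\alpha$ is a factor map of minimal $(G\times G)$-flows, and it is semi-open. The last assertion holds because each set $\{(R,y)\mid\diam R(y)\geq1/n\}$ is closed.

(3) Let $y\in D(R)$. Translates of contractible sets are contractible, so by minimality $\alpha(R)$ has an open neighbourhood $V$ with $p\circ V$ a singleton for some $p$. Choose an open $U\ni y$ with $R(\overline U)\subseteq V$, and consider
\[
\mathcal O=\{R'\in\R\mid R'(\overline U)\subseteq V\},\qquad
\mathcal C=\{R'\in\R\mid R'(U)\text{ is a singleton}\}.
\]
The set $\mathcal O$ is an open neighbourhood of $R$. The set $\mathcal C$ is invariant under $\{1\}\times G$. It is also closed, because $R'\notin\mathcal C$ exactly when $R'$ meets both $U\times U_0$ and $U\times U_1$ for some disjoint open sets $U_0,U_1$.

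Let $\R_0$ be the union of the minimal $(\{1\}\times G)$-subflows of $\R$. It is nonempty and $(G\times G)$-invariant, hence dense. Let $R'\in\R_0\cap\mathcal O$, and let $R''$ be the limit of $(1,g)R'$ along $p$. Since $U$ is open, $R''(U)\subseteq p\circ V$, so $R''\in\mathcal C$. As $R'$ lies in the $(\{1\}\times G)$-orbit closure of $R''$, also $R'\in\mathcal C$. By density $\mathcal O\subseteq\mathcal C$. In particular $R\in\mathcal C$, which means that $U\subseteq D(R)$.
\end{proof}

\subsection{Generic ping-pong}

\begin{thm}\label{thm: proximal}
Let $Y$ be a minimal proximal tame $G$-flow with more than one point. Then $G$ satisfies no law. If $Y$ has a contractible open set, then $G$ contains $F_2$.
\end{thm}

\begin{proof}
Fix a minimal subflow $\R\subseteq\E$, and apply Lemma \ref{lem: relations} both to $\R$ and to its image under inversion. The set
\[
\{(R,Q)\in\R^2\mid \alpha(Q^{e})\in D(R)\cap D(R^{-1})\text{ for }e=\pm1\}
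\]
is $G_\delta$, and its section over each $R$ is comeagre. It is therefore a dense $G_\delta$. By the Baire category theorem there are $R_1,\dots,R_4\in\R$ such that, writing $\alpha_i^e=\alpha(R_i^e)$ and $D_i=D(R_i)\cap D(R_i^{-1})$,
\begin{equation}\label{eq: general position}
\alpha_i^e\in D_j\qquad\text{for all $i\neq j$ and $e=\pm1$.}
\end{equation}
Since $Y$ has no isolated points, there is $y_0\in D_1\cap\dots\cap D_4$ different from all the $\alpha_i^e$. Choose $g_{i,n}\in G$ with $\gr(g_{i,n})\to R_i$ as $n\to\infty$. Then $\gr(g_{i,n}^{-1})\to R_i^{-1}$, and so
\begin{equation}\label{eq: attraction}
y_n\to y\in D_i\quad\Longrightarrow\quad g_{i,n}^ey_n\to\alpha_i^e\qquad(e=\pm1).
\end{equation}

Call a word $x_{i_m}^{e_m}\cdots x_{i_1}^{e_1}$ in $x_1,\dots,x_4$ \emph{alternating} if $m\geq1$, each $e_t$ is $\pm1$, and consecutive indices are distinct. By \eqref{eq: general position}, \eqref{eq: attraction} and induction on $m$, for every alternating word we have
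\[
g_{i_m,n}^{e_m}\cdots g_{i_1,n}^{e_1}\,y_0\longrightarrow\alpha_{i_m}^{e_m}\neq y_0 .
\]
If $w(a,b)$ is a nontrivial reduced word, then $w(x_1x_2,x_3x_4)$ is alternating. Putting $a_n=g_{1,n}g_{2,n}$ and $b_n=g_{3,n}g_{4,n}$, we get $w(a_n,b_n)\neq1$ for all large $n$. Thus $G$ satisfies no law in two variables. Since every free group of finite rank embeds in $F_2$, it satisfies no law at all.

Suppose now that $Y$ has a contractible open set, so that the sets $D_j$ are open. Choose closed neighbourhoods $N_i^e$ of $\alpha_i^e$ which miss $y_0$ and are contained in $\bigcap_{j\neq i}D_j$. By \eqref{eq: attraction} and compactness there is a single $n$ such that
\[
g_{i,n}^e\bigl(N_j^{e'}\cup\{y_0\}\bigr)\subseteq N_i^e\qquad\text{for all $i\neq j$ and $e,e'=\pm1$.}
\]
Every alternating word in $g_{1,n},\dots,g_{4,n}$ then moves $y_0$ into one of the sets $N_i^e$. Hence $a_n$ and $b_n$ generate a free group of rank two.
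\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main2}]
Let $X$ be a tame $G$-flow with no invariant measure. By Lemma \ref{lem: reduction} we may assume that $G$ is countable and $X$ is metrizable. Proposition \ref{prop: boundary} gives a minimal proximal subflow of $P(X)$. It is tame and has more than one point, so $G$ satisfies no law by Theorem \ref{thm: proximal}.
\end{proof}

\section{Expansive flows and contractible sets}\label{section: expansive}

Fix a tame $G$-flow $(X,d)$, a minimal proximal subflow $Y\subseteq P(X)$ and a measure $\lambda\in Y$. Expansiveness will not be assumed until Subsection \ref{subsection: splitting}. For Borel subsets of $X$, we write $S\subseteq^*S'$ if $\lambda(S\setminus S')=0$.

We have to find a contractible set in a proximal subflow of $P(X)$, whereas the hypothesis of expansiveness concerns $X$. We relate the two through an auxiliary flow $Z$. It plays the role of the isometric part in Glasner's structure theorem \cite{Gla18}, but we construct it directly.

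\subsection{A flow of measurable maps}

Let $L$ be the space of Borel maps $X\to X$, identified when they agree $\lambda$-almost everywhere. We give it the metric of convergence in measure,
\[
\rho(\xi,\eta)=\int d(\xi(x),\eta(x))\,d\lambda(x).
\]
The group $G$ acts on $L$ by homeomorphisms, through composition on the left. Let $\iota\in L$ be the identity map, and put
\[
Z=\overline{G\iota},\qquad K=\{k\in Z\mid k_*\lambda=\lambda\}.
\]
For $\xi\in L$ and $k\in K$ the composition $\xi k$ is a well defined element of $L$. We denote open balls of $Z$ by $B(\xi,\eps)$.

\begin{lemma}\label{lem: Z}
\leavevmode
\begin{enumerate}
\item $Z$ is a minimal tame flow. The set $K$ is a group under composition, and it acts on $Z$ on the right by isometries commuting with $G$.
\item If $u$ belongs to a minimal left ideal of $\beta G$ and $u\iota=\iota$, then $uZ\subseteq K$ and $u$ fixes $K$ pointwise.
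\item The function $\|k\|=\sup_{\xi\in Z}\rho(\xi k,\xi)$ on $K$ is invariant under inversion and conjugation, and $\|k\|\to0$ as $\rho(k,\iota)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every sequence in $G$ has a subsequence $(g_n)$ converging pointwise on $X$ to a Borel map. Then $(g_n\xi)$ converges in $L$ for every $\xi\in L$. Hence $Z$ is compact and tame. The map $\xi\mapsto\xi_*\lambda$ is a factor map $Z\to Y$, and $K$ is its fibre over $\lambda$.

For $k\in K$, the map $\xi\mapsto\xi k$ preserves $\rho$, commutes with $G$ and sends $\iota$ to $k$. It therefore maps $Z$ into $Z$ and $K$ into $K$. An isometric self-map of a compact metric space is onto, so $k'k=\iota$ for some $k'\in K$. Thus $K$ is a monoid with left inverses, that is, a group. A minimal subflow $Z'\subseteq Z$ maps onto $Y$, so it contains some $k\in K$. Then $Z'k^{-1}$ is a minimal subflow containing $\iota$, and it must be $Z$. This proves (1).

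In (2), the element $u$ is constant on $Y$ and fixes $\lambda$, so $uZ\subseteq K$. Moreover $uk=(u\iota)k=k$ for $k\in K$.

The invariance properties in (3) hold because $K$ acts by surjective isometries. If $k_n\to\iota$, then $\xi k_n\to\xi$ for all $\xi\in G\iota$. Isometries of a compact metric space which converge on a dense set converge uniformly, so $\|k_n\|\to0$.
\end{proof}

Let $T\subseteq X$ be a Borel set of positive measure which is $K$-invariant modulo null sets, and let $\lambda_T$ be the normalized restriction of $\lambda$ to $T$. Define
\[
\pi_T\colon Z\to P(X),\quad\pi_T(\xi)=\xi_*\lambda_T,\qquad Y_T=\pi_T(Z).
\]
The map $\pi_T$ is continuous and equivariant, and $\pi_T(\xi k)=\pi_T(\xi)$ for $k\in K$. By Lemma \ref{lem: Z}(1) and (2), \emph{$Y_T$ is a minimal proximal subflow of $P(X)$}. Our contractible set will lie in one of these flows.

\subsection{Regular points}

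If $S\subseteq X$ is Borel and $O_1,\dots,O_n\subseteq X$ are open, then
\begin{equation}\label{eq: open}
\Bigl\{(\eta_1,\dots,\eta_n)\in Z^n\Bigm|\lambda\Bigl(S\cap\bigcap_{j}\eta_j^{-1}(O_j)\Bigr)>0\Bigr\}\quad\text{is open.}
\end{equation}
This follows from Fatou's lemma, applied along almost everywhere convergent subsequences. At most points of $Z$ a stronger statement holds.

\begin{defn}
A point $\xi\in Z$ is \emph{regular} if the following holds for every Borel $S\subseteq X$ and every open $O\subseteq X$ with $\lambda(S\cap\xi^{-1}(O))>0$. There are an open neighbourhood $V$ of $\xi$ and a Borel set $S'\subseteq S$ of positive measure such that $S'\subseteq^*\eta^{-1}(O)$ for all $\eta\in V$.
\end{defn}

The next lemma is closely related to van Handel's bracketing theorem \cite{vH} and to the regularity of tame almost automorphic systems \cite{FGJO}. We give a direct proof.

\begin{lemma}\label{lem: regular}
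The set of regular points is $K$-invariant and dense in $Z$.
\end{lemma}

\begin{proof}
Invariance is immediate, since $K$ acts by homeomorphisms on $Z$ and by measure-preserving automorphisms on $(X,\lambda)$.

Fix a countable base $\mathcal B$ of $X$ closed under finite unions. For $A\in\mathcal B$, open $V\subseteq Z$ and $\xi\in Z$, put
\[
E_A(V)=\bigcup\{g^{-1}A\mid g\in G,\ g\iota\in V\},\qquad E_A(\xi)=\bigcap_{n\geq1}E_A(B(\xi,1/n)).
\]
Each $\eta\in V$ is an almost everywhere limit of a sequence in $G\iota\cap V$. Hence
\begin{equation}\label{eq: envelope}
\eta^{-1}(A)\subseteq^*E_A(V)\quad\text{and}\quad E_A(\eta)\subseteq E_A(V)\qquad\text{for all }\eta\in V.
\end{equation}
The second inclusion shows that $\xi\mapsto\lambda(E_A(\xi))$ is upper semicontinuous. The common continuity points of these functions, for $A\in\mathcal B$, therefore form a comeagre set. We show that any such point $\xi$ is regular. For $\eta\in B(\xi,1/n)$ we have
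\[
\lambda(E_A(\xi)\setminus E_A(\eta))\leq\lambda\bigl(E_A(B(\xi,1/n))\bigr)-\lambda(E_A(\eta)),
\]
and so
\begin{equation}\label{eq: continuity}
\lambda(E_A(\xi)\setminus E_A(\eta))\to0\qquad\text{as }\eta\to\xi.
\end{equation}

We claim that $E_A(\xi)\cap\xi^{-1}(A')$ is null whenever $A,A'\in\mathcal B$ have disjoint closures. Suppose not, and let $S_1,\dots,S_N$ be Borel subsets of this set, each of positive measure. By \eqref{eq: open} and \eqref{eq: continuity} there is an open $V\ni\xi$ such that
\[
\lambda(S_j\cap\eta^{-1}(A'))>0\quad\text{and}\quad\lambda(S_j\cap E_A(\eta))>0\qquad\text{for all $\eta\in V$ and $j\leq N$.}
\]
The open set $V_j=\{\eta\in V\mid\lambda(S_j\cap\eta^{-1}(A))>0\}$ is dense in $V$. Indeed, for nonempty open $V'\subseteq V$ we have $\lambda(S_j\cap E_A(V'))>0$, and since $G$ is countable some $g\iota\in V'$ lies in $V_j$. Consequently $V_1\cap\dots\cap V_N$ contains a point $g\iota$. For this $g$, all the sets $S_j\cap g^{-1}A$ and $S_j\cap g^{-1}A'$ have positive measure. By Remark \ref{rem: splitting} this contradicts the tameness of $X$, and the claim is proved.

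Now let $\lambda(S\cap\xi^{-1}(O))>0$, with $O$ open. Choose $A'\in\mathcal B$ with $\overline{A'}\subseteq O$ and $\lambda(S\cap\xi^{-1}(A'))>0$. Then choose $A\in\mathcal B$ containing $X\setminus O$, with closure disjoint from $\overline{A'}$. By the claim, for a small enough ball $V$ around $\xi$ the set
\[
S'=(S\cap\xi^{-1}(A'))\setminus E_A(V)
\]
has positive measure. By \eqref{eq: envelope}, $S'\subseteq^*\eta^{-1}(X\setminus A)\subseteq\eta^{-1}(O)$ for all $\eta\in V$.
\end{proof}

\subsection{Proximal tuples}

We first make Lemma \ref{lem: generic} uniform over a minimal left ideal.

\begin{lemma}\label{lem: uniform}
Let $M$ be a minimal left ideal of $\beta G$, let $u\in M$ be an idempotent fixing $\iota$, and let $\delta>0$. There is an open set $W\subseteq Z$ such that $\iota\in uW$ and $\diam(r\circ W)<\delta$ for all $r\in M$.
\end{lemma}

\begin{proof}
Put $H=\{w\in Z\mid uw=\iota\}$. Every $K$-orbit meets $H$, since $w(uw)^{-1}\in H$ for all $w\in Z$. The sets $Z_p$ are $K$-invariant, and they are comeagre by Lemma \ref{lem: generic}. Hence every finite intersection of them meets $H$.

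In particular, for each $r\in M$ there is an open set $W'$ meeting $H$ with $\diam(r\circ W')<\delta$. For fixed $W'$ this inequality is an open condition on $r$. By compactness there are open sets $W_1,\dots,W_m$ and points $w_i\in W_i\cap H$ such that every $r\in M$ satisfies $\diam(r\circ W_i)<\delta$ for some $i$.

Choose idempotents $v_i\in M$ with $v_iw_i=w_i$, and a point $w\in H\cap Z_{v_1}\cap\dots\cap Z_{v_m}$. Since $v_iu=v_i$,
\[
v_iw=v_iuw=v_iuw_i=v_iw_i=w_i.
\]
As $w\in Z_{v_i}$, a small enough open neighbourhood $W$ of $w$ satisfies $v_i\circ W\subseteq W_i$ for all $i$. For $r\in M$ we then have $r\circ W=r\circ(v_i\circ W)\subseteq r\circ W_i$ for every $i$, so $\diam(r\circ W)<\delta$.
\end{proof}

Next we show that points near a proximal pair become proximal after small corrections in $K$.

\begin{lemma}\label{lem: correction}
Let $(\theta_0,\theta_1)$ be a proximal pair in $Z$ and let $\gamma>0$. There is an open set $U\supseteq\{\theta_0,\theta_1\}$ with the following property. For all $n$ and all $\eta_1,\dots,\eta_n\in U$ there are $k_1,\dots,k_n\in K$ such that $\|k_j\|<\gamma$ for all $j$ and $(\eta_1k_1,\dots,\eta_nk_n)$ is proximal.
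\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $\|k\|<\gamma$ whenever $k\in K$ and $\rho(k,\iota)<\delta$. Take $M,u,W$ as in Lemma \ref{lem: uniform}. Since the pair is proximal and $Z$ is minimal, there is $h\in G$ with $h\theta_0,h\theta_1\in W$. Let $U=h^{-1}W$. For $\eta_j\in U$, the point $uh\eta_j$ lies in $K\cap(u\circ W)$, so it is within $\delta$ of $\iota$. Thus $k_j=(uh\eta_j)^{-1}$ satisfies $\|k_j\|<\gamma$ and $uh(\eta_jk_j)=\iota$.
\end{proof}

\subsection{Expansiveness, splitting and the alternative}\label{subsection: splitting}

Assume now that $X$ is expansive, with constant $c$. Cover the set of pairs at distance at least $c$ by finitely many products $A_{l,0}\times A_{l,1}$, $1\leq l\leq m$, of open sets with disjoint closures. Every pair of distinct points of $X$ then has a translate in one of these products.

\begin{lemma}\label{lem: split}
Suppose that none of the flows $Y_T$ has a contractible open set. Let $(\xi_1,\dots,\xi_N)$ be a proximal tuple in $Z$, let $V_j$ be an open neighbourhood of $\xi_j$, and let $S\subseteq X$ be a Borel set of positive measure. Then there are $g\in G$, $l\leq m$ and regular points $\xi_{j,0},\xi_{j,1}\in V_j$ such that the $2N$-tuple $(\xi_{j,i})$ is proximal and
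\[
\lambda\{x\in S\mid g\xi_{j,i}(x)\in A_{l,i}\text{ for all $j\leq N$ and $i\in\{0,1\}$}\}>0.
\]
\end{lemma}

\begin{proof}
Choose $\eps>0$ with $B(\xi_j,3\eps)\subseteq V_j$ for all $j$. Choose $0<\delta<\eps$ such that $\|k\|<\eps$ whenever $k\in K$ and $\rho(k,\iota)<\delta$. The set $\{p\in\beta G\mid p\xi_1=\dots=p\xi_N\}$ is a left ideal; let $M$ be a minimal left ideal contained in it. Let $u\in M$ be an idempotent fixing $\iota$, take $W$ from Lemma \ref{lem: uniform}, and put $C=u\circ W$. Then
\begin{equation}\label{eq: C}
\iota\in C=u\circ C,\qquad\diam(r\circ C)<\delta\quad\text{for all }r\in M.
\end{equation}

\emph{Step 1: a proximal pair of maps which differ on part of $S$.}
Let $T$ be the supremum of the sets $k^{-1}(S)$, $k\in K$, in the measure algebra of $\lambda$. Modulo null sets, $T$ is $K$-invariant and is the union of countably many of these sets. The set $\pi_T(W)$ has nonempty interior in $Y_T$, so by hypothesis $\pi_T(C)=u\circ\pi_T(W)$ is not a singleton. Choose $\zeta\in C$ with $\pi_T(\zeta)\neq\pi_T(\iota)$, and put $\kappa=(u\zeta)^{-1}\in K$. Since $u\zeta\in C$, \eqref{eq: C} gives $\|\kappa\|<\eps$.

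We have $\pi_T(\zeta\kappa)\neq\pi_T(\iota)$, so the set $\Delta=\{x\in T\mid(\zeta\kappa)(x)\neq x\}$ has positive measure. By the choice of $T$ there is $k\in K$ with $\lambda(S\cap k^{-1}(\Delta))>0$. Define
\[
\theta_0=k,\qquad\theta_1=\zeta\kappa k.
\]
This pair is proximal, because $u\theta_0=k=u\theta_1$. Also $\theta_0(x)\neq\theta_1(x)$ for almost all $x\in k^{-1}(\Delta)$. Since $X$ is expansive and $G$ is countable, there are $t\in G$ and $l\leq m$ such that
\[
\lambda\{x\in S\mid t\theta_0(x)\in A_{l,0}\text{ and }t\theta_1(x)\in A_{l,1}\}>0.
\]
By \eqref{eq: open} there is $0<\gamma<\eps$ such that, for any $2N$ points $\eta_{j,i}\in B(\theta_i,2\gamma)$,
\begin{equation}\label{eq: target}
\lambda\{x\in S\mid t\eta_{j,i}(x)\in A_{l,i}\text{ for all }j,i\}>0.
\end{equation}

\emph{Step 2: reaching this pair from near every $\xi_j$.}
Since $M\xi_1=Z$ and $uk=k$, there is $q\in uM$ with $q\xi_1=k$. By the choice of $M$, $q\xi_j=k$ for all $j$. We claim that
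\begin{equation}\label{eq: reach}
\theta_0,\theta_1\in q\circ B(\xi_j,2\eps)\qquad\text{for all }j\leq N.
\end{equation}
Fix $j$. Let $q'$ be the inverse of $q$ in the group $uM$, let $v\in M$ be an idempotent fixing $\xi_j$, and put $r=vq'\in M$. Then
\[
qr=qq'=u,\qquad rk=vq'q\xi_j=vu\xi_j=\xi_j.
\]
By \eqref{eq: C}, the set $r\circ(Ck)=(r\circ C)k$ has diameter less than $\delta$ and contains $rk=\xi_j$. It is thus contained in $B(\xi_j,\eps)$, and
\[
Ck=u\circ(Ck)=q\circ(r\circ(Ck))\subseteq q\circ B(\xi_j,\eps).
\]
This proves \eqref{eq: reach} for $\theta_0\in Ck$. For $\theta_1$, put $\kappa'=k^{-1}\kappa k$, so that $\|\kappa'\|<\eps$. Then
\[
\theta_1=(\zeta k)\kappa'\in q\circ\bigl(B(\xi_j,\eps)\kappa'\bigr)\subseteq q\circ B(\xi_j,2\eps).
\]

\emph{Step 3: the new tuple.}
Let $U$ be given by Lemma \ref{lem: correction} for $(\theta_0,\theta_1)$ and $\gamma$, and put $U_i=U\cap B(\theta_i,\gamma)$. By \eqref{eq: reach} there is a single $h\in G$ such that all the open sets $B(\xi_j,2\eps)\cap h^{-1}U_i$ are nonempty. Using Lemma \ref{lem: regular}, choose a regular point $\xi'_{j,i}$ in each of them. By the choice of $U$, there are $k_{j,i}\in K$ with $\|k_{j,i}\|<\gamma$ such that the tuple $(h\xi'_{j,i}k_{j,i})$ is proximal.

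Put $\xi_{j,i}=\xi'_{j,i}k_{j,i}$. These points are regular, they form a proximal tuple, and $\xi_{j,i}\in B(\xi_j,3\eps)\subseteq V_j$. Finally $h\xi_{j,i}\in B(\theta_i,2\gamma)$, so \eqref{eq: target} gives the conclusion with $g=th$.
\end{proof}

\begin{thm}\label{thm: contraction}
If $X$ is tame and expansive, then $P(X)$ has a minimal proximal subflow with a contractible open set.
\end{thm}

\begin{proof}
Suppose not, so that Lemma \ref{lem: split} applies. We construct $g_n\in G$ and $l_n\leq m$ such that all the sets
\[
O_\sigma=\bigcap_{t<n}g_t^{-1}A_{l_t,\sigma(t)},\qquad n\geq0,\ \sigma\in\{0,1\}^n,
\]
are nonempty. At stage $n$ we will have a proximal tuple $(\xi_\sigma)_{\sigma\in\{0,1\}^n}$ in $Z$, open sets $V_\sigma\ni\xi_\sigma$, and a Borel set $S_n$ of positive measure such that
\begin{equation}\label{eq: induction}
S_n\subseteq^*\eta^{-1}(O_\sigma)\qquad\text{for all $\sigma\in\{0,1\}^n$ and $\eta\in V_\sigma$.}
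\end{equation}
In particular $O_\sigma\neq\varnothing$. Start with $\xi_\varnothing=\iota$, $V_\varnothing=Z$ and $S_0=O_\varnothing=X$.

Given stage $n$, apply Lemma \ref{lem: split} with $S=S_n$. It gives $g_n$, $l_n$ and a proximal tuple of regular points $\xi_{\sigma i}\in V_\sigma$. By its conclusion and \eqref{eq: induction}, the set
\[
\{x\in S_n\mid\xi_{\sigma i}(x)\in O_{\sigma i}\text{ for all }\sigma,i\}
\]
has positive measure. Apply the definition of regularity to each of the $2^{n+1}$ points $\xi_{\sigma i}$ in turn, shrinking this set every time. This yields neighbourhoods $V_{\sigma i}$ and a set $S_{n+1}$ satisfying \eqref{eq: induction} at stage $n+1$.

Some value $l$ is taken by infinitely many $l_n$. The corresponding elements $g_n$ form an infinite independence set for $(A_{l,0},A_{l,1})$, contradicting tameness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main1}]
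Suppose that $X$ has no invariant measure. By Lemma \ref{lem: reduction} we may assume that $G$ is countable and $X$ is metrizable and expansive. The subflow of $P(X)$ given by Theorem \ref{thm: contraction} is tame and has more than one point. By Theorem \ref{thm: proximal}, $G$ contains $F_2$.
\end{proof}

\section{A null flow of a group without free subgroups}\label{section: counterexample}

Let $F$ be the free group on $a,b$. We perturb its action on the boundary $\partial F$ by letting each generator act trivially with small probability. This will be enough to force a relation in every nonabelian subgroup. Imposing relations at a small cost relative to a large finite quotient is an idea familiar from the constructions of Osin \cite{Osin} and Schlage-Puchta \cite{SP}.

\subsection{Erasing cocycles}

A \emph{cocycle} on an $F$-set $\Lambda$ is a map $c\colon F\times\Lambda\to F$ with $c(gh,x)=c(g,hx)c(h,x)$. Since $F$ is free, the values on $\{a,b\}\times\Lambda$ can be prescribed arbitrarily, and they determine $c$.

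\begin{defn}
A cocycle $c$ on a finite $F$-set $\Lambda$ is \emph{erasing} if $c(s,x)\in\{s,1\}$ for all $s\in\{a,b\}$ and $x\in\Lambda$. Its \emph{defect} is the proportion of points $x$ with $c(a,x)=1$ or $c(b,x)=1$. We say that $c$ \emph{kills} a subgroup $H\leq F$ if for every $x\in\Lambda$ there is $h\in H\setminus\{1\}$ with $hx=x$ and $c(h,x)=1$.
\end{defn}

\begin{lemma}\label{lem: erase}
Let $L_1,\dots,L_r$ be nonabelian subgroups of $F$ and let $\delta>0$. There is an erasing cocycle on a finite $F$-set which has defect less than $\delta$ and kills every $L_i$.
\end{lemma}

\begin{proof}
Passing to subgroups, we may assume that each $L_i$ is freely generated by two elements, of length at most $\ell$ say. Since $F$ is residually finite, it has a finite quotient $\Lambda$ in which the orders $n_i$ of the images of the $L_i$ are so large that
\[
\sum_{i\leq r}\frac{2\ell(1+\log_2n_i)}{n_i}<\delta.
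\]
Let $F$ act on $\Lambda$ by left translation. Two distinct positive words of length $\lfloor\log_2n_i\rfloor+1$ in the generators of $L_i$ have the same image in $\Lambda$. Hence some $h_i\in L_i\setminus\{1\}$, of length at most $2\ell(1+\log_2n_i)$, acts trivially on $\Lambda$.

Choose one point $x$ in each of the $|\Lambda|/n_i$ orbits of $L_i$. The cocycle identity expresses $c(h_i,x)$ as a product of factors $c(s,y)^{\pm1}$ with $s\in\{a,b\}$, one for each letter of $h_i$. The pairs $(s,y)$ which occur depend only on $h_i$ and $x$. Set $c(s,y)=1$ for all these pairs, for all $i$ and all chosen $x$, and set $c(s,y)=s$ otherwise. The defect is less than $\delta$, and $c(h_i,x)=1$ at each chosen point. For $g\in L_i$, the element $gh_ig^{-1}$ fixes $gx$, and
\[
c(gh_ig^{-1},gx)=c(g,x)c(h_i,x)c(g,x)^{-1}=1.
\]
So $c$ kills $L_i$.
\end{proof}

Enumerate the two-generated nonabelian subgroups of $F$ as $H_1,H_2,\dots$. We construct erasing cocycles $c_n$ on finite $F$-sets $\Omega_n$ such that $c_n$ kills $H_n$ for $n\geq1$. Let $\Omega_0$ be a point, with $c_0(g,\cdot)=g$.

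Suppose $c_{n-1}$ is given. For $\omega\in\Omega_{n-1}$, the stabilizer of $\omega$ in $H_n$ is a nonabelian free group, on which $c_{n-1}(\cdot,\omega)$ restricts to a homomorphism $\phi_\omega$. By Lemma \ref{lem: erase} there is an erasing cocycle $d_n$ on a finite $F$-set $\Lambda_n$, of defect less than $2^{-n-2}$, which kills the image of every injective $\phi_\omega$. Put $\Omega_n=\Omega_{n-1}\times\Lambda_n$ and
\[
g(\omega,x)=(g\omega,\,c_{n-1}(g,\omega)x),\qquad c_n(g,(\omega,x))=d_n(c_{n-1}(g,\omega),x).
\]
These formulas define an action and an erasing cocycle. To see that $c_n$ kills $H_n$, fix $(\omega,x)$. If $\phi_\omega$ is not injective, use a nontrivial element of its kernel. Otherwise use the preimage under $\phi_\omega$ of the element provided by $d_n$ at $x$.

Let $N_n$ be the normal subgroup of all $g\in F$ such that $g\omega=\omega$ and $c_n(g,\omega)=1$ for every $\omega\in\Omega_n$. Then $N_{n-1}\subseteq N_n$. Define
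\[
\Gamma=F\Big/\bigcup_nN_n.
\]

\begin{lemma}\label{lem: no free}
The group $\Gamma$ does not contain $F_2$.
\end{lemma}

\begin{proof}
A copy of $F_2$ in $\Gamma$ would lift isomorphically to some $H_n$, so it suffices to show that $H_n\cap N_n\neq\{1\}$. Let $H'$ be the kernel of the action of $H_n$ on $\Omega_n$. It has finite index in $H_n$, so it is a nonabelian free group. Since $c_n$ kills $H_n$ and $F$ is torsion-free, each of the homomorphisms $c_n(\cdot,\omega)\colon H'\to F$, $\omega\in\Omega_n$, has nontrivial kernel.

In a nonabelian free group, two nontrivial normal subgroups intersect nontrivially. Otherwise they would commute, and hence be cyclic, which is impossible. So these finitely many kernels have nontrivial intersection, and this intersection lies in $N_n$.
\end{proof}

\subsection{The flow}

Let $\Omega=\prod_{n\geq1}\Lambda_n$ be the inverse limit of the $F$-sets $\Omega_n$. The product $\mu$ of the uniform measures is $F$-invariant. For $\omega\in\Omega$ write $\omega_n$ for its image in $\Omega_n$. For $s\in\{a,b\}$, the sequence $c_n(s,\omega_n)$ takes values in $\{s,1\}$ and stays equal to $1$ once it is $1$. By the cocycle identity, $c_n(g,\omega_n)$ is then eventually constant for every $g\in F$. Its eventual value $c(g,\omega)$ is a Borel cocycle on $\Omega$. Each $c(g,\cdot)$ has finite range, and
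\begin{equation}\label{eq: defect}
\mu\{\omega\mid c(s,\omega)\neq s\}\leq\sum_{n\geq1}2^{-n-2}=\frac14\qquad(s\in\{a,b\}).
\end{equation}

Identify $\partial F$ with the space of infinite reduced words. The formula $g(\omega,y)=(g\omega,c(g,\omega)y)$ defines a Borel action of $F$ on $\Omega\times\partial F$, which factors through $\Gamma$. Let
\[
X=\{\sigma\in P(\Omega\times\partial F)\mid\text{the first marginal of $\sigma$ is $\mu$}\}.
\]
This is a compact metrizable convex set, on which $\Gamma$ acts affinely.

For Borel $E\subseteq\Omega$ and clopen $A\subseteq\partial F$, put $f_{E,A}(\sigma)=\sigma(E\times A)$. This function is continuous on $X$, since $E$ can be approximated in $\mu$-measure by clopen sets. The preimage of $E\times A$ under $g\in F$ is a finite disjoint union of sets of the same form. So $f_{E,A}\circ g$ is continuous, and $X$ is a $\Gamma$-flow.

Theorem \ref{thm: main3} follows from Lemma \ref{lem: no free} and the next result. Its first part is an instance of the principle, due to Ben Yaacov \cite{BY}, that averaging preserves the Vapnik--Chervonenkis property of families of real functions.

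\begin{thm}
The flow $\Gamma\curvearrowright X$ is null and has no invariant measure.
\end{thm}

\begin{proof}
A \emph{cylinder} is the set of words in $\partial F$ with a given nonempty prefix. The functions $f=f_{E,A}$ with $A$ a cylinder separate the points of $X$. For nullness it is therefore enough to bound, for such an $f$ and for $r<s$, the size of an independence set $\{g_1,\dots,g_n\}$ for $(\{f\leq r\},\{f\geq s\})$.

For every $e\in\{\pm1\}^n$, independence gives $\sigma,\sigma'\in X$ with $e_i(f(g_i\sigma)-f(g_i\sigma'))\geq s-r$ for all $i$. Hence
\begin{align*}
\frac{n(s-r)}2&\leq\sup_{\sigma\in X}\Bigl|\sum_ie_if(g_i\sigma)\Bigr|\\
&\leq\int_\Omega\max_{y\in\partial F}\Bigl|\sum_ie_i1_E(g_i\omega)1_A(c(g_i,\omega)y)\Bigr|\,d\mu(\omega).
\end{align*}
A translate of $A$ is the set of ends on one side of an edge of the Cayley tree, and $n$ edges cut the tree into at most $n+1$ components. For fixed $\omega$ the maximum thus involves at most $n+1$ sums $\sum_ie_it_i$ with $t_i\in\{0,1\}$. For uniformly random $e$, each such sum has fourth moment at most $3n^2$. Averaging over $e$ gives
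\[
\frac{n(s-r)}2\leq\bigl(3n^2(n+1)\bigr)^{1/4},
\]
which bounds $n$. So $X$ is null.

If $X$ had an invariant measure, its barycentre would be a fixed point $\sigma\in X$. Let $\nu$ be the second marginal of $\sigma$, and let $A_t$ be the cylinder of words beginning with the letter $t$. For $t\in\{a,b\}$, we have $t(\omega,y)\in\Omega\times A_t$ whenever $c(t,\omega)=t$ and $y\notin A_{t^{-1}}$. By invariance of $\sigma$ and \eqref{eq: defect}, $\nu(A_t)+\nu(A_{t^{-1}})\geq3/4$. Adding these inequalities for $t=a$ and $t=b$ gives $1\geq3/2$, a contradiction.
\end{proof}

\section{Definable amenability and fixed points}\label{section: applications}

In this section groups need not be countable and flows need not be metrizable.

\subsection{Set systems and NIP groups}

Let $G$ act on a nonempty set $S$. Call $A\subseteq S$ \emph{tame} if $(A,S\setminus A)$ has no infinite independence set in $G$. This holds in particular when $\{gA\mid g\in G\}$ has finite VC-dimension.

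\begin{thm}\label{thm: sets}
If $G$ does not contain $F_2$, then the Boolean algebra generated by the tame subsets of $S$ carries a $G$-invariant finitely additive probability measure.
\end{thm}

\begin{proof}
The algebra is $G$-invariant, so its Stone space is a zero-dimensional flow of the discrete group $G$. The indicator functions of the tame sets are tame and separate points. So the flow is tame, and Theorem \ref{thm: main1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: NIP}]
The left translates of a definable subset of $G(\mathcal M)$ form a uniformly definable family, which has finite VC-dimension by NIP. Apply Theorem \ref{thm: sets} to the action of $G(\mathcal M)$ on itself.
\end{proof}

\begin{example}\label{ex: curves}
Let $G$ act on a \emph{regular curve} $X$, that is, a metrizable continuum with a base of open sets with finite boundary. The circle and dendrites are examples. Such a space is locally connected, so the connected open sets $A$ with finite boundary form a base. We check that they are tame.

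Given distinct translates $A_0,A_1,\dots$ of $A$, pass to a subsequence in which any two boundaries intersect in the same set $P_0$. Put $P=\bigcup_{i<n}\partial A_i$. The pattern of membership in $A_0,\dots,A_{n-1}$ is constant on each component $E$ of $X\setminus P$. If $\overline E$ contains a point of $P\setminus P_0$, then the pattern of $E$ differs from that of this point at most at the one index whose boundary contains it. Otherwise $E$ is a component of $X\setminus P_0$, and $E\subseteq A_i$ forces $E=A_i$. So only $O(n)$ patterns occur, and the sequence is not independent.

An invariant finitely additive probability measure on an algebra containing a base gives an invariant measure, by integration of continuous functions. Thus, if $G$ does not contain $F_2$, Theorem \ref{thm: sets} shows that every subflow of $X$ has an invariant measure. This recovers the alternatives for curves mentioned in the introduction.
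\end{example}

\subsection{Fixed points}

\begin{proof}[Proof of Corollary \ref{cor: fixed points}]
Null flows are tame, so (1) implies (2).

A nontrivial continuous homomorphism to a compact group gives a translation flow with no fixed point. In this flow the orbit of every continuous function is totally bounded in norm, so the flow is null. Hence (2) implies (3).

Assume (3), and let $X$ be a tame flow. By Theorem \ref{thm: main2} it has an invariant measure $\mu$. The rest of the argument is standard. The Koopman representation on $L^2(\mu)$ is strongly continuous. By Proposition \ref{prop: Rosenthal} and dominated convergence, the orbits of continuous functions are relatively compact in $L^2(\mu)$, and by density so are all orbits. The closure of the image of $G$ in the unitary group is therefore compact, so the representation is trivial. Thus $f\circ g=f$ on the support of $\mu$ for all $f\in C(X)$ and $g\in G$, and every point of the support is fixed.
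\end{proof}

Using Theorem \ref{thm: main1} instead, the same argument shows that a minimally almost periodic group not containing $F_2$ has a fixed point on every zero-dimensional tame flow.

\begin{example}\label{ex: Burnside}
Let $B$ be the free Burnside group of rank two and odd exponent $n\geq665$, which is nonamenable \cite{Adian}. By the solution of the restricted Burnside problem \cite{Zel}, $B$ has a smallest subgroup $B_0$ of finite index. The group $B_0$ is finitely generated and nonamenable, and it has no nontrivial finite quotient. Finitely generated torsion subgroups of $\mathrm{GL}_d(\mathbb C)$ are finite by Schur's theorem, so $B_0$ is minimally almost periodic. By Corollary \ref{cor: fixed points}, $M_t(B_0)$ is a point.
\end{example}

Finally, Theorem \ref{thm: main2} gives a fixed point theorem of Ryll-Nardzewski type.

\begin{cor}
Let $G$ be a group satisfying a law, acting by linear isometries on a real Banach space $V$ which contains no isomorphic copy of $\ell^1$. Every nonempty, invariant, weak$^*$ compact convex set $Q\subseteq V^*$ contains a fixed point.
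\end{cor}

\begin{proof}
By Rosenthal's theorem \cite{Ros}, every bounded sequence in $V$ has a weakly Cauchy subsequence. So the elements of $V$ are tame functions on $Q$, and they separate points. By Theorem \ref{thm: main2} the flow $Q$ has an invariant measure, whose barycentre is fixed.
\end{proof}

\end{document}
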